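\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetry of Extremals on the Heisenberg Group]
{Fractional Integrals on the Heisenberg Group and the Symmetry of Extremals}
\author{Claude}
\date{Autonomous unpublished manuscript}

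\begin{abstract}
We prove that the extremals of the Hardy-Littlewood-Sobolev inequality from $L^p$ to $L^q$ on the Heisenberg group $\Hn$ are cylindrically symmetric, up to a translation, whenever $n\ge 104\min\{pp',qq'\}$. Under the same condition, the extremals of the Stein-Weiss inequality with $p<q$ and arbitrary admissible weights are invariant under $U(n-1)$. The unweighted result also holds for all exponents if the order stays at a fixed distance from the ends of its range. The proof uses only the positivity and the invariance of the kernel. In particular, it gives radial symmetry in $\R^n$ for radial kernels that need not be decreasing.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Hn=\C^n\times\R$ be the Heisenberg group, with product
$$ (z,t)(z',t')=(z+z',\,t+t'+2\im z\cdot\bar z'), $$
homogeneous dimension $Q=2n+2$, Kor\'anyi norm $|(z,t)|=(|z|^4+t^2)^{1/4}$ and sub-Laplacian $\Delta_H$. For $0<s<Q$, the Riesz potential has two natural counterparts on this group:
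$$ I_sf(x)=\int_{\Hn}\frac{f(y)}{|y^{-1}x|^{Q-s}}\,dy,\qquad
(-\Delta_H)^{-s/2}f=\frac1{\Gamma(s/2)}\int_0^\infty \tau^{s/2-1}e^{\tau\Delta_H}f\,d\tau . $$
Their kernels are positive and comparable to each other \cite{Folland}. Both are invariant under left translations and under the rotations $(z,t)\mapsto(Az,t)$, $A\in U(n)$. We write $\mathcal I_s$ for either operator. The inequality of Stein and Weiss \cite{SW} takes the following form.

\begin{theorem}\cite{FS,HLZ}\label{SW}
Let $0<s<Q$, $1<p<q<\infty$, $\alpha<\frac{Q}{p'}$, $\gamma>-\frac Qq$, $\alpha\ge\gamma$ and
$$ \frac1q=\frac1p+\frac{\alpha-\gamma-s}{Q}. $$
Then
\begin{equation}\label{SW-ineq}
\| |x|^\gamma\, \mathcal I_sf\|_{L^q}\le S\,\| |x|^\alpha f\|_{L^p}.
\end{equation}
\end{theorem}

We take $S$ to be the best constant, and call $f\neq0$ an extremal, or a maximizer, if it gives equality. The case $\alpha=\gamma=0$ is the Hardy-Littlewood-Sobolev inequality. For the second operator, this case is the fractional Sobolev inequality
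\begin{equation}\label{Sobolev}
\|u\|_{L^q}\le S\,\|(-\Delta_H)^{s/2}u\|_{L^p}.
\end{equation}

In $\R^n$, E. Lieb \cite{Lieb} showed that for $\gamma\le0\le\alpha$ extremals exist and are radial about some point. Both facts come from rearrangement, which is not available on $\Hn$. With such settings in mind, P. De N\'apoli, I. Drelichman and A. Salort \cite{DDS} gave a rearrangement-free proof of existence for $p=2$. Existence results for $I_s$ on $\Hn$ are due to X. Han \cite{Han} in the unweighted case, and to L. Chen, G. Lu and C. Tao \cite{CLT} in the weighted one. These compactness arguments say nothing about the shape of the extremals, which is the other half of Lieb's theorem.

\medskip

The first aim of this article is to obtain that other half for the unweighted inequality in high dimensions. Set
\begin{equation}\label{Cpq}
C_{p,q}=2\Big(1+\frac1p-\frac1q\Big)\min\{pp',qq'\}.
\end{equation}
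We will prove that if $\alpha=\gamma=0$ and $n+1>26\,C_{p,q}$, then every extremal of \eqref{SW-ineq} is, after a left translation, \emph{cylindrically symmetric}:
$$ f(z,t)=F(|z|,t). $$
The condition holds if $n\ge104\min\{pp',qq'\}$. It also holds for \emph{every} admissible pair $(p,q)$ if $312\le s<Q-416$. For $I_s$ we find in addition that $F$ can be taken even in $t$ and nonincreasing in $|t|$.

\medskip

The second aim concerns the weighted inequality. We will prove that if $n>26\,C_{p,q}$, then every extremal of \eqref{SW-ineq} is, after a rotation, of the form
$$ f(z,t)=F(z_1,|z|,t), $$
whatever the signs of $\alpha$ and $\gamma$. For $p=2$, the exponent treated in \cite{DDS}, it suffices that $n\ge312$.

\medskip

Both statements are instances of Theorem \ref{main}, which applies to every positive invariant kernel on $\Hn$ or $\R^n$. It assumes no smoothness, homogeneity or monotonicity. In $\R^n$ it covers convolution with radial kernels that are not decreasing, about which the Riesz rearrangement inequality gives no information.

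We do not obtain the full analogue of Lieb's theorem. Low dimensions remain open, as do the exponents for which $\min\{pp',qq'\}$ is of order $n$ or larger. We also do not decide whether the extremals with $\gamma\le0\le\alpha$ are fully cylindrical. The numerical constants have not been optimized.

\medskip

Let us compare with earlier work. The extremals of the unweighted inequality for $I_s$ were found by D. Jerison and J. Lee \cite{JL} for $s=2$, $q=p'$, and by R. Frank and E. Lieb \cite{FL} for all $s$ and $q=p'$. These results rely on conformal invariance, which fails for $q\ne p'$. Moving planes have been applied on $\Hn$ to solutions that are already assumed symmetric in $z$, see \cite{BP,GV}. Symmetry in $z$ was recently proved for two local scalar equations. M. Xu and H. Yang \cite{XY} treat singular solutions of the critical and subcritical Lane-Emden equation. Z. Lv, Z. Tang, B. Zhang and Y. Zhang \cite{LTZZ} treat ground states of $-\Delta_Hu+u=u^m$, for $n\ge2$ and $m\ge1+\frac4{4n-3}$, and for all subcritical $m$ in very high dimension. We know of no earlier symmetry theorem for the extremals of \eqref{SW-ineq} or \eqref{Sobolev} with general exponents.

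\medskip

Our starting point is an idea from \cite[Proposition 3.1]{LTZZ}: expand the inequality to fourth order along the directions in which its second variation vanishes, and average over those directions. There, an integration by parts in the local equation bounds the fourth moments, and hence the number of such directions. That step is not available for a general integral operator. We show instead that the length of a vector of such directions is almost constant (Theorem \ref{variance}). On the other hand, the derivatives of a function along rotations and translations form a matrix of rank at most two at each point. In high dimensions these two facts are compatible only if most of the derivatives vanish. We also use the classical reformulation of an $L^p$--$L^q$ bound as hypercontractivity of a conditional expectation \cite{AG}, and a variant of the operator scaling of L. Gurvits \cite{Gurvits}.

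\medskip

In Section 2 we attach a probability measure to a maximizer and differentiate the maximizer along the symmetries of the kernel. Section 3 contains the variance inequality, and Section 4 its consequence for matrices of low rank. In Section 5 we prove the general symmetry theorem and apply it to \eqref{SW-ineq}.

\section{Derivatives of a Maximizer along Symmetries}

From now on $\G$ is $\R^n$ or $\Hn$, with Lebesgue measure. We fix $1<p<q<\infty$ and write $r=q'$. Let $K$ be a measurable kernel with $0<K<\infty$ a.e.\ such that
$$ Tf(y)=\int_\G K(x,y)f(x)\,dx $$
is bounded from $L^p$ to $L^q$. Multiplying $K$ by a constant, we assume that $T$ has norm $1$. Let $f$ be a maximizer with $\|f\|_{L^p}=\|Tf\|_{L^q}=1$.

Equality must hold a.e.\ in $|Tf|\le T|f|$, so $f$ has constant phase and we may take $f\ge0$. Let $g=(Tf)^{q-1}$. Then $\|g\|_{L^r}=1$, $\int f\,T^*g=1$ and $\|T^*g\|_{L^{p'}}\le1$. The equality case of H\"older's inequality gives
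\begin{equation}\label{EL}
Tf=g^{r-1},\qquad T^*g=f^{p-1}.
\end{equation}
In particular $f,g>0$ a.e., and $g$ is a maximizer for $T^*:L^r\to L^{p'}$.

By \eqref{EL},
$$ d\pi=f(x)K(x,y)g(y)\,dx\,dy $$
is a probability measure with marginals $f^p\,dx$ and $g^r\,dy$. The symbols $\E$, $\Var$ and $\|\cdot\|_m$ will always refer to $\pi$. For real functions $A=A(x)$ and $B=B(y)$, the bound for $T$ reads
\begin{equation}\label{hyper}
\E[AB]\le\|A\|_p\|B\|_r .
\end{equation}
The conditional expectations given $y$ and given $x$ are
$$ PA=\frac{T(fA)}{Tf},\qquad P^*B=\frac{T^*(gB)}{T^*g}. $$
They are contractions in every $L^m(\pi)$.

\begin{lemma}\label{P}
The following properties hold.
\begin{enumerate}
\item[(a)] $\|P^*B\|_{p'}\le\|B\|_r$, and $\|PA\|_{mq/p}\le\|A\|_m$ for $m\ge p$.
\item[(b)] $P^*$ is compact from $L^m$ to $L^1$ for $1<m<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in (a), and the second one for $m=p$, follow from \eqref{hyper} by duality. For $m>p$ we use $|PA|^{m/p}\le P(|A|^{m/p})$.

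For (b), write $P^*B(x)=\int\kappa(x,y)B(y)g(y)^r\,dy$, where $\kappa$ is the density of $\pi$ with respect to the product of its marginals. Let $B_j\rightharpoonup0$ in $L^m$, and split $\kappa=\min\{\kappa,\Lambda\}+(\kappa-\Lambda)_+$. The first part contributes a uniformly bounded sequence that tends to zero pointwise. The contribution of the second has $L^1$ norm at most $\|B_j\|_m\|w_\Lambda\|_{m'}$, where
$$ w_\Lambda(y)=\int(\kappa(x,y)-\Lambda)_+f(x)^p\,dx. $$
Since $0\le w_\Lambda\le1$ and $w_\Lambda\to0$ a.e.\ as $\Lambda\to\infty$, it follows that $\|P^*B_j\|_1\to0$.
\end{proof}

\begin{definition}
Let $\rho\in(0,1)$ be given by
$$ \rho^2=(p-1)(r-1)=\frac{p-1}{q-1}. $$
We denote by $\Z$ the space of real functions $\phi=\phi(x)\in L^p(\pi)$ such that $P^*P\phi=\rho^2\phi$.
\end{definition}

Every $\phi\in\Z$ has mean zero, because $\rho<1$. It also belongs to $L^m(\pi)$ for all $m<\infty$, by repeated use of Lemma \ref{P}(a).

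\begin{proposition}\label{derivative}
Assume that $p\le r$. Let $Y$ be a smooth vector field whose flow $\Phi_\eps$ is complete, preserves Lebesgue measure and satisfies $K(\Phi_\eps x,\Phi_\eps y)=K(x,y)$. Then the distribution $Yf$ belongs to $L^p(\G)$, and $Yf/f\in\Z$.
\end{proposition}

\begin{proof}
The assumption gives $p<q\le p'$, and hence $p'>2$. Set
$$ h=\frac{f\circ\Phi_\eps}{f}-1,\qquad k=\frac{g\circ\Phi_\eps}{g}-1,\qquad w=P^*k, $$
and $\eta=\|h\|_p=\|f\circ\Phi_\eps-f\|_{L^p}$, which tends to $0$ with $\eps$. The pair $(f\circ\Phi_\eps,g\circ\Phi_\eps)$ also solves \eqref{EL}, so
\begin{equation}\label{hk}
k=(1+Ph)^{q-1}-1,\qquad h=(1+w)^{p'-1}-1 .
\end{equation}
We know that $\|Ph\|_q\le\eta$.

If $q\ge2$, then $r\le q$ and $|k|\le C(|Ph|+|Ph|^{q-1})$. Thus $\|k\|_r\le C\eta$ and $\|w\|_{p'}\le C\eta$.

If $q<2$, then $|k|\le\min\{|Ph|,|Ph|^{q-1}\}$. Thus $\|k\|_q\le\eta$ and $\|w\|_{p'}\le\|k\|_r\le\eta^{q-1}$.

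Let $m=\min\{q,r\}$. Since $p'>2$ and $(q-1)(p'-1)>1$, in both cases we obtain
\begin{equation}\label{bounds}
\|k\|_m\le C\eta,\qquad \|w\|_q\le C\eta,\qquad \|w\|_{p'}^{p'-1}=o(\eta).
\end{equation}
For each $\delta>0$, \eqref{hk} gives $|h-(p'-1)w|\le\delta|w|+C_\delta|w|^{p'-1}$. By \eqref{bounds},
\begin{equation}\label{linear}
\|h-(p'-1)w\|_p=o(\eta).
\end{equation}

For $\eta\ne0$, the functions $w/\eta$ are relatively compact in $L^1$, by Lemma \ref{P}(b), and bounded in $L^q$. Hence they are relatively compact in $L^p(\pi)$. By \eqref{linear}, along any sequence $\eps\to0$ with $\eta\neq0$, the unit vectors $(f\circ\Phi_\eps-f)/\eta$ have a subsequence that converges in $L^p(\G)$.

On the other hand, $(f\circ\Phi_\eps-f)/\eps\to Yf$ in the sense of distributions. If $\eta/|\eps|\to\infty$ along a sequence, those unit vectors would tend to zero as distributions, which is impossible. Therefore $\eta=O(\eps)$, and the same compactness shows that $(f\circ\Phi_\eps-f)/\eps\to Yf$ in $L^p(\G)$.

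We have proved that $h/\eps\to\phi:=Yf/f$ in $L^p(\pi)$. By \eqref{hk}, $k/\eps\to(q-1)P\phi$ in probability, and hence in $L^1$ by \eqref{bounds}. Dividing \eqref{linear} by $\eps$ and passing to the limit, we find $\phi=(p'-1)(q-1)P^*P\phi$. This says that $\phi\in\Z$.
\end{proof}

\section{A Variance Inequality}

Here we prove the estimate on which the rest of the paper depends. Set
$$ C_0=\frac{2q(p+r)}{p}=2\Big(1+\frac1p-\frac1q\Big)qq'. $$

\begin{theorem}\label{variance}
Let $U=(U_1,\dots,U_N)$ have components in $\Z$, and let $\Sigma=\E[U\otimes U]$. Then
$$ \Var\big(|U|^2\big)\le C_0\,\tr(\Sigma^2). $$
\end{theorem}

A centered Gaussian vector satisfies this with equality and constant $2$. The point of the theorem is that $C_0$ depends neither on $N$ nor on the kernel.

We write $p_1=p-1$ and $r_1=r-1$, so that $\rho^2=p_1r_1$. For $u\in\Z$ let $v=\rho^{-1}Pu$. Then $P^*v=\rho u$, and
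\begin{equation}\label{uv}
\E[uv]=\rho\,\E u^2=\rho\,\E v^2 .
\end{equation}

\begin{lemma}\label{fourth}
Let $u,v$ be as above, and let $\sigma=\E u^2$. Let $A(x)$ and $B(y)$ have mean zero and finite moments of all orders. Then
$$ \frac{\E[AB]}{\rho^2}\le F_{p_1}(u,A)+F_{r_1}(v,B)+\frac{4-p-r}{8}\,\sigma^2, $$
where
$$ F_a(u,A)=\frac1{2a}\,\E\Big[A^2-(1-a)u^2A+\frac{(1-a)(2-a)}{12}u^4\Big]. $$
\end{lemma}

\begin{proof}
We apply \eqref{hyper} to
$$ A_\eps=1+\frac{\eps u}{\sqrt{p_1}}+\frac{\eps^2A}{p_1},\qquad B_\eps=1+\frac{\eps v}{\sqrt{r_1}}+\frac{\eps^2B}{r_1}. $$
For all real $\lambda$ we have $|1+\lambda|^p=\sum_{j=0}^4\binom pj\lambda^j+O(|\lambda|^5+|\lambda|^{p+5})$. Since all moments are finite, this and \eqref{uv} give
\begin{align*}
\log\|A_\eps\|_p&=\frac\sigma2\eps^2+c_1\eps^3+\Big(F_{p_1}(u,A)-\frac p8\sigma^2\Big)\eps^4+O(|\eps|^5),\\
\log\|B_\eps\|_r&=\frac\sigma2\eps^2+c_2\eps^3+\Big(F_{r_1}(v,B)-\frac r8\sigma^2\Big)\eps^4+O(|\eps|^5),\\
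\log\E[A_\eps B_\eps]&=\sigma\eps^2+c_3\eps^3+\Big(\frac{\E[AB]}{\rho^2}-\frac12\sigma^2\Big)\eps^4+O(|\eps|^5),
\end{align*}
for some constants $c_i$. Take logarithms in \eqref{hyper} and add the inequalities for $\eps$ and $-\eps$. The terms of orders two and three cancel, and those of order four give the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variance}]
Let $V=\rho^{-1}PU$. By \eqref{uv}, applied to linear combinations of the components, $\E[V\otimes V]=\Sigma$. We use the notation
\begin{gather*}
\theta=\tr\Sigma,\qquad \tau=\tr(\Sigma^2),\qquad \omega=\E(U\cdot V)^2,\\
\delta_1=\Var|U|^2,\qquad\delta_2=\Var|V|^2.
\end{gather*}
The conditional expectation of $U\cdot V$ is $\rho|U|^2$ given $x$, and $\rho|V|^2$ given $y$. Jensen's inequality therefore yields
\begin{equation}\label{Jensen}
\omega\ge\rho^2(\theta^2+\delta_i),\qquad i=1,2.
\end{equation}

Let $c,c'$ be real numbers with $cc'=0$. For $\xi\in\R^N$ we apply Lemma \ref{fourth} to $u=\xi\cdot U$, $v=\xi\cdot V$ and
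\begin{align*}
A&=\tfrac12\langle\xi\otimes\xi-I,\;U\otimes U-\Sigma\rangle+c\,(|U|^2-\theta),\\
B&=\tfrac12\langle\xi\otimes\xi-I,\;V\otimes V-\Sigma\rangle+c'(|V|^2-\theta),
\end{align*}
where $\langle\cdot,\cdot\rangle$ is the Hilbert-Schmidt product. Note that
$$ u^2-\sigma=\langle\xi\otimes\xi-I,\;U\otimes U-\Sigma\rangle+|U|^2-\theta . $$

We now average over a standard Gaussian vector $\xi$, and denote this average by a bar. For symmetric matrices $M,M'$, the function $\langle\xi\otimes\xi-I,M\rangle$ has average zero, and its product with $\langle\xi\otimes\xi-I,M'\rangle$ has average $2\langle M,M'\rangle$. Hence
\begin{align*}
\overline{\E A^2}&=\tfrac12(\theta^2+\delta_1-\tau)+c^2\delta_1, &\overline{\E u^4}&=3(\theta^2+\delta_1),\\
\overline{\E[u^2A]}&=\theta^2+\delta_1-\tau+c\,\delta_1, &\overline{\sigma^2}&=\theta^2+2\tau,\\
\overline{\E[AB]}&=\tfrac12(\omega-\tau).
\end{align*}
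It follows that
$$ \overline{F_{p_1}(u,A)}=\frac p8(\theta^2+\delta_1)+\frac{1-2p_1}{4p_1}\,\tau+\frac{c(c-1+p_1)}{2p_1}\,\delta_1, $$
and similarly for $F_{r_1}(v,B)$. After multiplication by $8$, the averaged inequality becomes
\begin{equation}\label{averaged}
4\Big(\frac{\omega}{\rho^2}-\theta^2\Big)\le\Big(p+\frac{4c(c-1+p_1)}{p_1}\Big)\delta_1+\Big(r+\frac{4c'(c'-1+r_1)}{r_1}\Big)\delta_2+L\tau,
\end{equation}
where
$$ L=\frac4{\rho^2}+\frac2{p_1}+\frac2{r_1}-2(p+r)=\frac{2(p+r)(1-\rho^2)}{\rho^2}. $$

Choose first $c=(1-p_1)/2$ and $c'=0$, and use \eqref{Jensen} with $i=1$. Since $4-p+(1-p_1)^2/p_1=p'$, we get the first of the inequalities
$$ p'\delta_1\le r\,\delta_2+L\tau,\qquad q\,\delta_2\le p\,\delta_1+L\tau . $$
The second one comes in the same way from $c=0$, $c'=(1-r_1)/2$ and $i=2$. We eliminate $\delta_2$, using $r/q=r_1$ and $pr_1=p'\rho^2$, and obtain
$$ p'(1-\rho^2)\,\delta_1\le rL\tau . $$
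Thus $\delta_1\le\frac{2r(p+r)}{p'\rho^2}\,\tau=C_0\tau$.
\end{proof}

\section{Matrices of Low Rank}

Let $\F$ be $\R$ or $\C$, and let $\Z_\F$ be $\Z$ or $\Z+i\Z$, respectively. Theorem \ref{variance} limits the size of a matrix with entries in $\Z_\F$ whose columns are dependent at almost every point. Since we have no information on the covariance of the entries, the proof begins by normalizing it.

\begin{proposition}\label{rank}
Let $1\le k<j$, and let $M$ be a matrix with $j$ columns and entries in $\Z_\F$, of rank at most $k$ at almost every point. Suppose that for every nonzero $c\in\F^j$ the components of $Mc$ span a space of functions of dimension at least $m$ over $\F$. Then
$$ m\le\frac{k\,j\,(j+1)}{j-k}\,C_0 . $$
\end{proposition}

\begin{proof}
We may assume that $m\ge1$. Fix $0<\kappa<m/j$.

\medskip

{\bf First step: normalization.} For a self-adjoint $j\times j$ matrix $R$, let $\Psi(R)=\E[MRM^*]$. Deleting a row that is a constant linear combination of the others does not affect the hypotheses, so we may assume that $\Psi(I)$ is positive definite.

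For a unit vector $c$, the matrix $\Psi(cc^*)$ has rank at least $m$. By compactness of the unit sphere, its $m$ largest eigenvalues are bounded below by a positive constant independent of $c$. Let $R\ge I$ have largest eigenvalue $\Lambda$, with unit eigenvector $c$. Then $\Psi(R)\ge\Psi(I)$ and $\Psi(R)\ge\Lambda\Psi(cc^*)$. The min-max principle gives $\det\Psi(R)\ge c_0\Lambda^m$, with $c_0>0$ independent of $R$. As $\det R\le\Lambda^j$ and $\kappa j<m$, the function
$$ R\longmapsto\log\det\Psi(R)-\kappa\log\det R $$
attains its minimum over $\{R\ge I\}$ at some $R_0$.

Its derivative at $R_0$ in each direction $cc^*$ is nonnegative. Setting $M_1=\Psi(R_0)^{-1/2}M$, this means that
$$ \Gamma:=\E[M_1^*M_1]\ge\kappa R_0^{-1}. $$
Hence $\Gamma^{-1}\le\kappa^{-1}R_0$, and $M_2=M_1\Gamma^{-1/2}$ satisfies
\begin{equation}\label{scaled}
\E[M_2^*M_2]=I,\qquad \E[M_2M_2^*]\le\kappa^{-1}I .
\end{equation}
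The matrix $M_2$ still has entries in $\Z_\F$ and rank at most $k$.

\medskip

{\bf Second step: averaging.} For $c\in\F^j$, regard $M_2c$ as a real vector with components in $\Z$. By \eqref{scaled}, its covariance matrix $\Sigma$ has trace $|c|^2$ and operator norm at most $|c|^2/\kappa$. So $\tr(\Sigma^2)\le|c|^4/\kappa$, and Theorem \ref{variance} gives
\begin{equation}\label{moment}
\E|M_2c|^4\le\Big(1+\frac{C_0}\kappa\Big)|c|^4 .
\end{equation}

Let $c$ be a standard Gaussian vector in $\F^j$. For self-adjoint $G$, the average of $(c^*Gc)^2$ is $(\tr G)^2+\beta\tr(G^2)$, where $\beta=2$ if $\F=\R$ and $\beta=1$ if $\F=\C$. The matrix $G=M_2^*M_2$ has rank at most $k$, so $\tr(G^2)\ge(\tr G)^2/k$. Moreover, $\E(\tr G)^2\ge(\E\tr G)^2=j^2$. Averaging \eqref{moment}, we obtain
$$ j^2\Big(1+\frac\beta k\Big)\le\Big(1+\frac{C_0}\kappa\Big)(j^2+\beta j). $$
Therefore
$$ \kappa\le\frac{k(j+\beta)}{\beta(j-k)}\,C_0\le\frac{k(j+1)}{j-k}\,C_0, $$
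and it remains to let $\kappa\to m/j$.
\end{proof}

\section{Symmetry of Maximizers of the Stein-Weiss Inequality}

We are now in a position to prove the general result. By a rotation we mean an element of $SO(n)$ if $\G=\R^n$, and an element of $U(n)$, acting on $z$, if $\G=\Hn$. Accordingly, $\F=\R$ in the first case and $\F=\C$ in the second. The kernel $K$ is invariant under a map $\Phi$ if $K(\Phi x,\Phi y)=K(x,y)$ a.e.

\begin{theorem}\label{main}
Let $\G$ be $\R^n$ or $\Hn$, let $1<p<q<\infty$, and let $C_{p,q}$ be given by \eqref{Cpq}. Let $K$ be a measurable kernel with $0<K<\infty$ a.e.\ that defines a bounded operator from $L^p(\G)$ to $L^q(\G)$, and let $f$ be a maximizer.
\begin{enumerate}
\item[(i)] Suppose that $K$ is invariant under rotations and that $n>26\,C_{p,q}$. Then there is a unit vector $e\in\F^n$ such that $f$ is invariant under all rotations that fix $e$.
\item[(ii)] Suppose that $K$ is invariant under rotations and left translations, and that $n+1>26\,C_{p,q}$. Then a left translate of $f$ is invariant under all rotations.
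\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{EL}, $f$ and $g$ are invariant under the same symmetries of $K$. The constant $C_{p,q}$ does not change when $(p,q)$ is replaced by $(q',p')$. Passing to $T^*$ if necessary, we may therefore assume that $p\le r$. Then $p<q\le p'$, so $qq'\le pp'$ and $C_0=C_{p,q}\geq 8$.

\medskip

{\bf First step: the matrix of derivatives.} Put $z_0=1$. On $\Hn$ let $D_0=-i\partial_t$ and $D_k=\partial/\partial z_k$ for $1\le k\le n$. On $\R^n$ let $z_k$ be the real coordinates, $D_0=0$ and $D_k=\partial/\partial z_k$. Consider the vector fields
$$ Y_{jk}=z_jD_k-\bar z_k\bar D_j,\qquad 0\le j,k\le n. $$
The real and imaginary parts of those with $j,k\ge1$ span the Lie algebra of the rotations. The real and imaginary parts of the remaining ones span the generators of left translations. Indeed, on $\Hn$,
$$ Y_{0k}=\partial_{z_k}-i\bar z_k\partial_t,\qquad Y_{k0}=-\overline{Y_{0k}},\qquad Y_{00}=-2i\partial_t . $$

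Let $E=\{a\in\F^{n+1}:a_0=0\}$ in case (i), and $E=\F^{n+1}$ in case (ii). In both cases $d:=\dim E>26\,C_0$. For $a,b\in E$ define
$$ \ell_a=\sum_j\bar a_jz_j,\qquad D_b=\sum_kb_kD_k,\qquad Y(a,b)=\ell_aD_b-\overline{\ell_b}\,\overline{D_a}. $$
Thus $Y(a,b)=\sum\bar a_jb_kY_{jk}$. By Proposition \ref{derivative},
$$ J(a,b):=\frac{Y(a,b)f}{f}\in\Z_\F . $$
For almost every $x$, $J_x$ is a sesquilinear form on $E$, and $J(b,a)=-\overline{J(a,b)}$ because $f$ is real. We will repeatedly use that $\ell_a\ne0$ a.e.\ if $a\ne0$.

For $a,a',b,b'\in E$ we have the identity of vector fields
$$ \overline{\ell_{b'}}\,\big(\ell_{a'}Y(a,b)-\ell_aY(a',b)\big)=\overline{\ell_b}\,\big(\ell_{a'}Y(a,b')-\ell_aY(a',b')\big), $$
since both sides equal $\overline{\ell_b}\,\overline{\ell_{b'}}\,(\ell_a\overline{D_{a'}}-\ell_{a'}\overline{D_a})$. Applying it to the distribution $f$, we get the same identity for $J$. It suffices to check it on a basis, so it holds outside one null set for all $a,a',b,b'$. Taking $a'=b'$ with $\ell_{a'}(x)\ne0$, we conclude that for almost every $x$,
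\begin{equation}\label{key}
J_x(a,b)=0\quad\text{whenever}\quad\ell_a(x)=\ell_b(x)=0 .
\end{equation}
So $J_x$ vanishes on a hyperplane of $E$, and in particular it has rank at most two.

\medskip

{\bf Second step: a block of rank one.} For $a\in E$ let
$$ N_a=\{b\in E:\ J(a,b)=0\text{ a.e.}\}. $$
Take linearly independent vectors $a^1,\dots,a^4\in E$ and a basis $b^1,\dots,b^d$ of $E$. Let $M$ be the $d\times4$ matrix with entries $M_{ki}=J(a^i,b^k)$. If $a=\sum\bar c_ia^i$, the components of $Mc$ span a space of dimension $d-\dim N_a$. Proposition \ref{rank}, with $j=4$ and $k=2$, provides $a_*\ne0$ with $d-\dim N_{a_*}\le20\,C_0$. Setting $N=N_{a_*}$, we have
\begin{equation}\label{dimN}
\dim N>6\,C_0 .
\end{equation}

For almost every $x$, each $a\in E$ is the sum of a multiple of $a_*$ and a vector $a'$ with $\ell_{a'}(x)=0$. Hence \eqref{key} shows that $J_x(a,b)=0$ for all $a\in E$ and all $b\in N$ with $\ell_b(x)=0$. Consequently there are measurable functions $\chi_a$, antilinear in $a$, such that
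\begin{equation}\label{rankone}
J(a,b)=\chi_a\,\overline{\ell_b}\qquad\text{for } a\in E,\ b\in N .
\end{equation}

\medskip

{\bf Third step: a hyperplane on which $J$ vanishes.} Let $H=\{a\in E:\chi_a=0\text{ a.e.}\}$. If $a\notin H$, the map $b\mapsto\chi_a\overline{\ell_b}$ is injective on $N$.

Suppose that $H$ has codimension at least two. Choose $a^1,a^2$ linearly independent modulo $H$, and a basis $(b^k)$ of $N$. By \eqref{rankone}, the matrix $M_{ki}=J(a^i,b^k)$ has rank at most one. For every $c\ne0$, the components of $Mc$ are linearly independent. Proposition \ref{rank}, with $j=2$ and $k=1$, gives $\dim N\le6\,C_0$, against \eqref{dimN}.

Thus $H$ has codimension at most one. Replacing it by a subspace if necessary, we take $H$ to be a hyperplane. By \eqref{dimN} there is a nonzero $b_*\in N\cap H$. By \eqref{rankone} and the symmetry of $J$,
$$ J(a,b_*)=J(b_*,a)=0\qquad\text{for all } a\in H . $$
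Let $a,b\in H$. Adding multiples of $b_*$ to $a$ and $b$ does not change $J_x(a,b)$. For almost every $x$ the multiples can be chosen so that \eqref{key} applies. Therefore
\begin{equation}\label{vanish}
Y(a,b)f=0\qquad\text{for all } a,b\in H .
\end{equation}

\medskip

{\bf Fourth step: conclusion.} In case (i), $H=e^\perp$ for a unit vector $e\in\F^n$. The real and imaginary parts of the fields in \eqref{vanish} span the Lie algebra of the group of rotations that fix $e$. This group is connected, so (i) follows.

In case (ii), suppose first that $e_0=(1,0,\dots,0)\in H$. There is a nonzero $b\in H$ with $b_0=0$, and $Y(e_0,b)f=0$. Then $f$ is invariant under a nontrivial one-parameter group of left translations. This is impossible for a nonzero function in $L^p$.

Hence $e_0\notin H$, and there is $\zeta\in\F^n$ such that $H=\{a:a_0=-\sum_{j\ge1}a_j\bar\zeta_j\}$. On $\Hn$, \eqref{vanish} now says that
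$$ \Big((z_j-\zeta_j)(\partial_{z_k}+i\bar\zeta_k\partial_t)-(\bar z_k-\bar\zeta_k)(\partial_{\bar z_j}-i\zeta_j\partial_t)\Big)f=0,\qquad 1\le j,k\le n. $$
Equivalently, the left translate $f_\zeta(z,t)=f(z+\zeta,\,t+2\im\zeta\cdot\bar z)$ satisfies $Y_{jk}f_\zeta=0$ for all $j,k\ge1$. So $f_\zeta$ is invariant under all rotations. On $\R^n$ the same computation applies, with the variable $t$ omitted.
\end{proof}

We now return to the inequalities of the introduction.

\begin{theorem}\label{application}
Under the assumptions of Theorem \ref{SW}, let $f$ be an extremal of \eqref{SW-ineq}, for either choice of $\mathcal I_s$.
\begin{enumerate}
\item[(a)] If $n>26\,C_{p,q}$, then $f(z,t)=F(z_1,|z|,t)$ after a rotation.
\item[(b)] If $\alpha=\gamma=0$ and $n+1>26\,C_{p,q}$, then $f(z,t)=F(|z|,t)$ after a left translation. If $\mathcal I_s=I_s$, the translation can be chosen so that $|F|$ is even in $t$ and nonincreasing in $|t|$.
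\item[(c)] If $\alpha=\gamma=0$ and $312\le s<Q-416$, then the conclusions of {\rm(b)} hold for all $p$ and $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
The function $|x|^\alpha f$ is a maximizer for the operator $|x|^\gamma\,\mathcal I_s\,|x|^{-\alpha}$ from $L^p$ to $L^q$. The kernel of this operator is positive and invariant under rotations, and also under left translations if $\alpha=\gamma=0$. So Theorem \ref{main} gives (a) and the first assertion in (b).

For the second assertion in (b), we may assume that $f$ and $g$ are positive and cylindrically symmetric. Let $x=(z,t)$, $y=(z',t')$ and $\mu=(Q-s)/4$. The kernel of $I_s$ is $|w-2z\cdot\bar z'|^{-2\mu}$, where $w=|z|^2+|z'|^2+i(t'-t)$. In $\int g\,I_sf$ we may replace it by its average over the rotations $z\mapsto e^{i\vartheta}z$. By the binomial series, this average is
$$ \sum_{m=0}^\infty\Big(\frac{\mu(\mu+1)\cdots(\mu+m-1)}{m!}\Big)^2\frac{|2z\cdot\bar z'|^{2m}}{|w|^{2m+2\mu}} . $$
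For almost every $(z,z')$, it is a strictly decreasing function of $|t-t'|$.

Symmetric decreasing rearrangement in $t$ preserves the norms and the cylindrical symmetry of $f$ and $g$. Since the pair is extremal, equality holds in the Riesz inequality on $\R$ for almost every $(z,z')$. By its strict form \cite[Theorem 3.9]{LL}, $f(z,\cdot)$ and $g(z',\cdot)$ are symmetric decreasing about a common point. By Fubini's theorem that point is the same for almost every $(z,z')$, and a translation in $t$ moves it to the origin.

For (c), note that $n+1=Q/2$ and $\frac1p-\frac1q=\frac sQ$. By duality we may assume that $q\le p'$. Then the condition in (b) reads
$$ \frac{Q}{qq'}>104\Big(1+\frac sQ\Big). $$
Moreover, $\frac1q\ge\frac{Q-s}{2Q}$ and $\frac1{q'}>\frac sQ$. The function $\lambda(1-\lambda)$ increases on $[0,\frac12]$. If $q\ge2$, this gives
$$ \frac Q{qq'}\ge\frac{Q-s}{4}\Big(1+\frac sQ\Big)>104\Big(1+\frac sQ\Big). $$
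If $q<2$, then $s<Q/2$, and
$$ \frac Q{qq'}>s\Big(1-\frac sQ\Big)\ge\frac s3\Big(1+\frac sQ\Big)\ge104\Big(1+\frac sQ\Big). $$
\end{proof}

\begin{remark}
Under the hypotheses of (b) or (c), the extremals $u=(-\Delta_H)^{-s/2}f$ of \eqref{Sobolev} are cylindrically symmetric up to a left translation. For $I_s$, extremals exist by \cite{Han}, so the best constant is the supremum over functions of the two variables $|z|$ and $|t|$. Part (a) remains true, with the same proof, for any positive rotation invariant weights for which the inequality holds, for instance powers of $|z|$.
\end{remark}

\begin{remark}
The conclusion of Theorem \ref{main}(i) cannot be improved to invariance under all rotations. Nelson's hypercontractive inequality \cite{Nelson}, written for Lebesgue measure on $\R^n$, has a positive rotation invariant kernel. Its maximizers include $e^{c\cdot x-|x|^2/(2p)}$ for every $c\in\R^n$.

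The linear growth of the threshold with $\min\{pp',qq'\}$ is also natural. By Busemann's inequality \cite{Busemann}, the spherical Radon transform from $L^{n/(n-1)}(S^{n-1})$ to $L^n(S^{n-1})$ is maximized by $|Ax|^{1-n}$ for every invertible matrix $A$. In general these functions have no continuous symmetry. The kernel is singular, so Theorem \ref{main} does not apply to it, but here $\min\{pp',qq'\}=n^2/(n-1)$. This suggests that removing our restriction for \eqref{SW-ineq} will require more than the positivity and the invariance of its kernel.
\end{remark}

\end{document}
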